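\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\pr}{\operatorname{price}}
\newcommand{\nnz}{\operatorname{nnz}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\load}{\operatorname{load}}

\begin{document}

\title{Optimal $\ell_p$ Row Selection in Input-Sparsity Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a randomized algorithm that picks and rescales $O(d/\epsilon^2)$ rows of an $n$-by-$d$ matrix $A$ so that $\norm{Ax}_1$ is preserved within a factor $1+\epsilon$ for every $x$. Its running time is $O(\nnz(A))+\poly(d/\epsilon)$, and it extends to every fixed $0<p<2$. The row count is optimal. Lewis weight sampling needs an additional factor of $\log d$, and the recent theorems that remove this factor do not come with efficient constructions. Our algorithm enforces polynomially many local constraints, and we show that its randomness takes care of all the others.
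\end{abstract}

\section{Introduction}

Many computations on a tall matrix can be carried out on a few of its rows instead. Given an $n\times d$ matrix $A$ and an error parameter $\epsilon$, the goal is a matrix $A'$ made of few rescaled rows of $A$ with
\[
\norm{A'x}_p\approx_{1+\epsilon}\norm{Ax}_p\qquad\text{for all }x\in\R^d,
\]
where $a\approx_\gamma b$ means $a/\gamma\le b\le\gamma a$.

For $p=2$, Batson, Spielman and Srivastava~\cite{BSS} find $O(d/\epsilon^2)$ such rows in polynomial time. For $p=1$, Talagrand~\cite{Tal} showed that $O(d\log d/\epsilon^2)$ rows suffice, and Cohen and Peng~\cite{CP} found them in input-sparsity time by computing and sampling with Lewis weights~\cite{Lew}. Dai and Kosov~\cite{DKa} recently obtained the order $d\log d$ for independent sampling at all $0<p<2$. Independent sampling cannot do better, because of the coupon collector problem.

The logarithm is not needed for existence. Reis and Rothvoss~\cite{RR} proved that $O(d/\epsilon^2)$ rows suffice for $p=1$. This was extended to $0<p<2$ by Song and Zhang~\cite{SZ}, and to $1<p<2$ by Dai and Kosov~\cite{DKb}. The construction in~\cite{RR} takes time exponential in the number of rows. Its authors note the lack of a polynomial-time construction, and point to an obstacle: the zonotope containment test that one would use to check a candidate is coNP-complete. To our knowledge, no polynomial-time algorithm for any $p<2$ was known to output $o(d\log d)$ rows, even for constant $\epsilon$. We prove the following.

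\begin{theorem}\label{thm:main}
Fix $0<p<2$. Given an $n\times d$ matrix $A$ and $0<\epsilon<1$, a randomized algorithm running in time $O(\nnz(A))+\poly(d/\epsilon)$ returns a matrix $S$ with $O(d/\epsilon^2)$ rows and one nonzero entry per row such that, with high probability,
\[
\norm{SAx}_p\approx_{1+\epsilon}\norm{Ax}_p\qquad\text{for all }x\in\R^d.
\]
\end{theorem}

Cut sparsifiers show that $\Omega(d/\epsilon^2)$ rows are necessary when $d\ge C/\epsilon^2$~\cite{AKW}, and Song and Zhang~\cite{SZ} extend this to all $\epsilon\ge d^{-O(1)}$. Figure~\ref{fig:summary} compares the results for $p=1$. In that case the theorem also gives a polynomial-time approximation of any zonotope in $\R^d$ by one with $O(d/\epsilon^2)$ segments.

\begin{figure}[ht]
\centering
\begin{tabular}{|l|l|l|}
\hline
Source & Row count & Running time\\ \hline
Cohen and Peng~\cite{CP} & $d\log d/\epsilon^2$ & input-sparsity\\ \hline
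Reis and Rothvoss~\cite{RR} & $d/\epsilon^2$ & exponential\\ \hline
Theorem~\ref{thm:main} & $d/\epsilon^2$ & input-sparsity\\ \hline
\end{tabular}
\caption{Row selection for $p=1$}
\label{fig:summary}
\end{figure}

Our additive polynomial is much larger than the $d^{\omega+\theta}$ of~\cite{CP}, and we have not tried to reduce it. The output is not certified, the constants depend on $p$, and we do not treat $p>2$.

Several ingredients come from earlier work. Sparsifying by repeated partial coloring is due to Reis and Rothvoss~\cite{RR20,RR}, and we color with Rothvoss's algorithm~\cite{Rot}. We use the new polynomial-time algorithms for the Kadison--Singer problem~\cite{EJ,Kat} as a black box. Checking small connected configurations and leaving large ones to a union bound goes back to Beck~\cite{Beck} and to Bilu and Linial~\cite{BL}. We also use Maurey's sampling argument~\cite{Pis}, ball growing~\cite{Awe}, and the perceptron (or Kaczmarz) iteration. The closest work in method is the equal-weight discretization theorem of Dai and Kosov~\cite{DKc}. It too uses integer combinations of frame vectors, a bounded-degree structure and the Kadison--Singer theorem, there combined with the local lemma. It is stated as an existence result, and gives $d\epsilon^{-2}\log^3(2/\epsilon)$ rows for $p=1$.

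Section~\ref{sec:overview} collects background and states our main tool, a localization theorem, which is proved in Section~\ref{sec:local}. Section~\ref{sec:dict} builds the dictionaries to which we apply it. Section~\ref{sec:round} analyzes one round of row removal, and Section~\ref{sec:alg} gives the complete algorithm.

\section{Background and Overview}\label{sec:overview}

The constants in $C$, $O(\cdot)$, $\lesssim$ and $\approx$ depend only on $p$. High probability means $1-d^{-C}$ for any prescribed $C$. We count arithmetic operations and ignore rounding. The Euclidean norm is written $|\cdot|$, and functions act on vectors entrywise. When a finite set $T$ carries positive masses $\mu_i$, we write $\int h\,d\mu=\sum_i\mu_ih_i$ and $\norm{h}^2=\int h^2\,d\mu$.

The Lewis weights $\bar w$ of a matrix with nonzero rows $a_i$ are defined by $\bar w_i^{2/p}=a_i^T(A^T\overline W^{1-2/p}A)^+a_i$.

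\begin{fact}\label{fact:lewis}
Let $0<p<2$.
\begin{enumerate}
\item The Lewis weights sum to the rank of $A$, and $|a_i^Tx|^p\le\bar w_i\norm{Ax}_p^p$.
\item Deleting rows does not decrease the weights of the other rows \cite[Lemma 5.5]{CP}.
\item The weights can be $2$-approximated in polynomial time. For fixed $\vartheta>0$ they can be $n^\vartheta$-approximated, with high probability, in time $O(\nnz(A))+\poly(d)$ (\cite[Lemma 2.4]{CP} with~\cite{CLM}).
\end{enumerate}
\end{fact}

The proof of part 2 in~\cite{CP} works with pseudo-inverses when the rank drops. Given $w\approx_2\bar w$, put $Q=A^TW^{1-2/p}A$ and work in the row space of $A$. Set $\mu_i=|Q^{-1/2}a_i|^p$ and $u_i=Q^{-1/2}a_i/|Q^{-1/2}a_i|$. Then
\begin{equation}\label{eq:frame}
\mu_i\approx\bar w_i,\qquad \sum_i\mu_iu_iu_i^T\approx I,\qquad |a_i^Tx|^p=\mu_i|\ip{u_i}{Q^{1/2}x}|^p .
\end{equation}
So we may think of the rows as unit vectors with masses.

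We need two results from discrepancy theory. The first is the constructive form of the theorem of Marcus, Spielman and Srivastava~\cite{MSS}.

\begin{fact}[\cite{EJ,Kat}]\label{fact:ks}
If $\sum_iv_iv_i^T=I$ and $|v_i|^2\le\delta$ for all $i$, then signs $s_i=\pm1$ with $\|\sum_is_iv_iv_i^T\|_{\rm op}\le35\sqrt\delta$ can be found in deterministic polynomial time.
\end{fact}

\begin{fact}[\cite{Rot}]\label{fact:rot}
There is a constant $c>0$ with the following property. Let $K\subseteq\R^m$ be closed, symmetric and convex, with Gaussian measure at least $e^{-cm}$. With probability $1-e^{-\Omega(m)}$, the point of $K\cap[-1,1]^m$ nearest to a standard Gaussian vector has at least $cm$ coordinates in $\{-1,1\}$.
\end{fact}

A round of our algorithm replaces $\mu_i$ by $(1+s_i)\mu_i$, where $s_i=-1$ for many $i$. It needs $s$ to be nearly orthogonal to every vector $(|\ip{u_i}{x}|^p)_i$. We will write all these vectors as sums of vectors that have short descriptions.

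\begin{definition}
A \emph{decoder} with root set $V$ is a deterministic algorithm that maps a root $j\in V$ and a nonempty binary string to a vector in $\R^T$, in time polynomial in the problem data and the string length. The root and the string form a \emph{description} of that vector. Its \emph{length} is the length of the string. The \emph{price} of $h\in\R^T$ is
\[
\pr(h)=\inf\Big\{\sum_l|c_l|\sqrt{\kappa_l}\,\norm{h_l}\ :\ h=\sum_lc_lh_l,\ \ h_l\text{ has a description of length }\kappa_l\Big\},
\]
where countable sums are allowed.
\end{definition}

The root is not counted in the length, since a partial coloring can afford about one constraint per row.

\begin{lemma}\label{lem:color}
Suppose $\mu_i\le t$ on $T$, and fix a decoder with root set $V$. In time polynomial in the data and $1/\varphi$ we can find $s\in[-1,1]^T$ such that, with probability $1-\varphi$, it has $\Omega(|T|)$ entries equal to $-1$ and
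\[
\Big|\int sh\,d\mu\Big|\lesssim\sqrt{t\log(2+|V|/|T|)}\;\pr(h)\qquad\text{for all }h.
\]
\end{lemma}

\begin{proof}
Let $\ell=\log(2+|V|/|T|)$. The vector $\mu h=(\mu_ih_i)_i$ satisfies $|\mu h|\le\sqrt t\norm h$. It is therefore enough to have
\begin{equation}\label{eq:slab}
|\ip{s}{\mu h}|\le C\sqrt{\kappa\ell}\,|\mu h|
\end{equation}
whenever $h$ has a description of length $\kappa$. If $|T|$ is bounded by a constant, a negated standard basis vector does this.

Otherwise, list all descriptions of length at most $\kappa_0=2\log_2(|V|/\varphi)+C$, and let $K$ be the intersection of their slabs~\eqref{eq:slab}. There are $|V|2^\kappa$ descriptions of length $\kappa$. A Gaussian violates each with probability at most $2e^{-C^2\kappa\ell/2}$. For large $C$ these probabilities sum to at most $c|T|/2$, so \v Sid\'ak's inequality~\cite{Sid} shows that $K$ has measure at least $e^{-c|T|}$. Let $s$ be the point in Fact~\ref{fact:rot}.

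The map from the Gaussian to $s$ is odd and $1$-Lipschitz. By Gaussian concentration, $s$ violates a given longer constraint with probability at most $4^{-\kappa}$. The total over $\kappa>\kappa_0$ is at most $\varphi^2/C$. Repeat $O(\log(1/\varphi))$ times until $c|T|$ coordinates are $\pm1$, and negate $s$ if needed. It suffices to compute the projection to accuracy $1/|T|$: rounding the coordinates that close to $\pm1$ moves $s$ by $O(1)$, which only changes the constant in~\eqref{eq:slab}.
\end{proof}

We will approximate $x$ by sparse integer combinations of dictionary vectors. Listing the support of such a combination costs about $\log d$ bits per entry, and this is where the logarithm would enter. The next theorem removes it. We use pairs of integers so that the theorem covers differences of two approximations.

\begin{theorem}[Localization]\label{thm:local}
Let $0<\alpha\le1$ and $D\ge2$. Let $B=(b_{ij})\in\R^{T\times V}$ satisfy $\sum_jb_{ij}^2\le D$ for all $i$, and $\sum_i\mu_ib_{ij}^2\le D$ for all $j$. Let $f:\R^2\to[-D,D]$ be efficiently computable, $D$-Lipschitz, and zero on the unit disc. There is a decoder with root set $V$ such that, for every $z\in(\Z^2)^V$,
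\[
\pr(f(Bz))\le C(\log D)^C\Big(\sum_j|z_j|^\alpha+\int\big(f(Bz)^2+\min\{1,|Bz|^4\}\big)\,d\mu\Big).
\]
Here $C$ depends only on $\alpha$.
\end{theorem}

To prove it, we split the support of $z$ into small clusters that barely interact, and a remainder. A small cluster is described from its own root. The remainder is either in a large cluster or under the influence of many weak interactions. In both cases a tiny sample of the support locates it. Each such split reduces the number of bits per entry by a power, and we iterate.

\section{Splitting a Sparse Vector into Clusters}\label{sec:local}

This section proves Theorem~\ref{thm:local}, and its constants depend only on $\alpha$. Elements of $V$ are \emph{sources} and elements of $T$ are \emph{targets}. The \emph{weight} of source $j$ is $|z_j|^\alpha$, which is at least $1$ if $z_j\ne0$. We write $z_S$ for the restriction of $z$ to $S$.

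The decoder executes the recipes given below, selected by a tag in the string, and outputs $0$ on malformed strings. Lists are self-delimiting. A set of at most $k$ elements of a known set of size at most $ke^\Lambda$ takes $O(k(1+\Lambda))$ bits. The random choices in this section belong to the analysis only. Their outcomes are written into the descriptions.

\subsection{Levels and states}

Put $\theta=\alpha/100$, and define levels $h\ge-1$ by
\[
\Lambda_0=D^{C_1},\qquad\Lambda_{h-1}=\Lambda_h^{1-\theta/2},\qquad\eta_h=\exp\big(-(\log\Lambda_h)^{C_2}\big).
\]
Choose $C_2\ge2$ so that $\eta_h\le\eta_{h-1}^{100}$, and then choose $C_1$ large. We use repeatedly that $1/\eta_{h-1}$ exceeds any fixed power of $\Lambda_h$, and that any fixed positive power of $\Lambda_h$ exceeds $D$ and $\log(1/\eta_h)$. For $\beta\in(\R^2)^T$, define
\[
G_h(v)=f(v)^2+\min\{1,(|v|-\eta_h)_+^4\},\qquad
\load_h(z,\beta)=\sum_j|z_j|^\alpha+\int G_h(Bz+\beta)\,d\mu .
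\]

\begin{definition}
A \emph{state} at level $h\ge0$ consists of $z$, a background $\beta$, a set $W\supseteq\operatorname{supp}z$, and a budget $k\ge\max\{1,\load_h(z,\beta)\}$, such that:
\begin{enumerate}
\item[(S1)] $|W|\le ke^{\Lambda_h}$;
\item[(S2)] $(h,W,\beta)$ can be computed from a root and at most $k-\load_h(z,\beta)+\Lambda_h$ bits;
\item[(S3)] $\beta=0$ if $k<\Lambda_h^{1+\theta}$.
\end{enumerate}
Its \emph{pattern} is $f(Bz+\beta)$.
\end{definition}

\begin{lemma}\label{lem:step}
The pattern of a state at level $h$ with budget $k$ is a signed sum of the patterns of its children, plus a vector of price at most $k/\Lambda_h$. The budgets of the children sum to at most $(1+2\Lambda_h^{-\theta/2})k$. If $h\ge1$, the children are states at level $h-1$. If $h=0$, a child with budget $k'$ has a pattern of price $O(k'\sqrt{\log(1/\eta_0)})$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
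Let $z\ne0$. Start at the first level $h\ge0$ with $\Lambda_h\ge\log|V|$, taking $W=V$, $\beta=0$ and $k=\load_h(z,0)$. Apply Lemma~\ref{lem:step} repeatedly. Since $\sum_h\Lambda_h^{-\theta/2}=O(1)$, the total budget at each level is $O(k)$, and the error vectors have total price $O(k)$. The final patterns have total price $O(k(\log D)^{C_2/2})$.
\end{proof}

We now prove Lemma~\ref{lem:step}. Write $\Lambda,\eta$ for the parameters of level $h$, and $\Lambda',\eta'$ for those of level $h-1$. Put $y=Bz+\beta$ and
\[
L=\Lambda^{1+\theta},\qquad M=L^{1/\alpha},\qquad\sigma=\Lambda^{-2},\qquad
r=\begin{cases}\lceil\Lambda^{1-\theta}\rceil&h\ge1,\\ \lceil L\rceil&h=0.\end{cases}
\]

\subsection{Constructing the children}

Let $H_{jj'}=\sum_i\mu_ib_{ij}^2b_{ij'}^2$. The rows of $H$ sum to at most $D^2$. Two distinct sources are \emph{adjacent} if $H_{jj'}\ge\eta^{15}$, and \emph{far} otherwise. This defines a graph $\Gamma$ on $V$ of degree at most $\eta^{-16}$.

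A target $i$ is \emph{linked} to $j$ if $|b_{ij}|>\eta^3$. A target is linked to at most $D\eta^{-6}$ sources, and a source is linked to targets of total mass at most $D\eta^{-6}$. Write $B=B^{\rm s}+B^{\rm w}$, where $B^{\rm s}$ holds the linked entries. We first assume $k\ge L$.

\paragraph{Large entries.}
At most $k/L$ sources have weight at least $L$. Add their contribution $Bz_{\rm large}$ to $\beta$, and call the result $\beta_1$. Let $R$ be the rest of the support. Then $|R|\le k$, $|z_j|\le M$ on $R$, and
\[
y=B^{\rm s}z_R+\phi,\qquad\text{where }\phi=\beta_1+B^{\rm w}z_R .
\]
A source $j\in R$ is \emph{heavy} if its ball of radius $2r$ in the induced graph $\Gamma[R]$ has weight at least $L$. It is \emph{tame} if it is not heavy and
\begin{equation}\label{eq:tame}
\sum_{j'\in R\text{ far from }j}H_{jj'}\le\eta^{14}.
\end{equation}

\paragraph{A first sample.}
There is a set $Q\subseteq R$ such that, with $\hat\phi=\beta_1+\sigma^{-1}B^{\rm w}z_Q$:
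\begin{enumerate}
\item[(Q1)] $|Q|\le k/L$;
\item[(Q2)] all but $k/L$ of the sources in $R$ that violate~\eqref{eq:tame} satisfy $\sum_{j'\in Q}H_{jj'}\ge\sigma\eta^{14}/2$;
\item[(Q3)] the targets with $|\hat\phi_i-\phi_i|>\eta$ have mass at most $k\eta^{-3}$;
\item[(Q4)] those among them that are linked to a tame source have mass at most $\eta k$.
\end{enumerate}
To see this, include each element of $R$ independently with probability $\sigma$. By Markov's inequality, it suffices that each of the four quantities has expectation at most a fifth of its bound. This is clear for (Q1). For (Q2), the far terms are each below $\eta^{15}$, so by Chebyshev's inequality a given source fails with probability at most $4\eta/\sigma$. For (Q3), the expectation of $\int|\hat\phi-\phi|^2d\mu$ is at most $kDM^2/\sigma$.

For (Q4), fix a tame $j$. Together with its neighbors in $R$, it accounts for fewer than $L$ sources. These contribute at most $LM\eta^3/\sigma\le\eta/2$ to $|\hat\phi_i-\phi_i|$. The far sources contribute a centered term with second moment at most $M^2\sigma^{-1}\sum_{j'\text{ far}}b_{ij'}^2$. On targets linked to $j$ we have $1\le\eta^{-6}b_{ij}^2$. By Chebyshev's inequality and~\eqref{eq:tame}, the expected mass of the failing targets linked to $j$ is at most $4M^2\sigma^{-1}\eta^{14-2-6}\le\eta/5$. Summing over $j$ gives (Q4).

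\paragraph{Marking.}
Let $T^*=\{i:|\hat\phi_i|>3\eta\}$. A target in $T^*$ has $|y_i|>2\eta$, or is linked to $R$, or is counted in (Q3). Hence
\[
\mu(T^*)\le k\eta^{-4}+kD\eta^{-6}+k\eta^{-3}\le k\eta^{-7}.
\]
Let $W_0\subseteq V$ consist of:
\begin{enumerate}
\item[(a)] the \emph{centers}, a maximal set of heavy sources at pairwise distance more than $4r$ in $\Gamma[R]$;
\item[(b)] all $j\in V$ with $\sum_{j'\in Q}H_{jj'}\ge\sigma\eta^{14}/2$, and the exceptions in (Q2);
\item[(c)] all $j\in V$ for which the targets in $T^*$ linked to $j$ have mass at least $\eta$.
\end{enumerate}
There are at most $k/L$ centers, since their balls are disjoint. Double counting in (b) and (c) gives $|W_0|\le k\eta^{-16}$.

Call $j\in R$ \emph{free} if its distance in $\Gamma[R]$ from $W_0\cap R$ exceeds $6r$. Every heavy source is within $4r$ of a center. So every source within distance $2r$ of a free source in $\Gamma[R]$ is tame and lies outside $W_0$.

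\paragraph{Peeling.}
Put $R_0=R$. While $R_{l-1}$ contains a free source, take the first one, $j_l$. Consider the spheres of radii $r+1,\dots,2r$ around it in $\Gamma[R_{l-1}]$. Their total weight is less than $L$, so one of them, $J_l$, has weight less than $L/r$. Let $I_l$ be the ball strictly inside this sphere, and set $R_l=R_{l-1}\setminus I_l$.

Thus $J_l$ contains all the neighbors of $I_l$ in $R_l$. If $J_l\ne\emptyset$, then $|I_l|\ge r$. When $h=0$, every $J_l$ is empty, so only whole components of $\Gamma[R]$ are removed. Let $I=\bigcup_lI_l$ and $R'=R\setminus I$.

\paragraph{A second sample.}
Put $\bar y=y-B^{\rm s}z_I=Bz_{R'}+\beta_1+B^{\rm w}z_I$. There is a set $Q'\subseteq I$ with $|Q'|\le k/L$ such that
\begin{equation}\label{eq:second}
\mu\{|y'-\bar y|>\eta\}\le\eta k,\qquad\text{where }\beta'=\beta_1+\sigma^{-1}B^{\rm w}z_{Q'},\quad y'=Bz_{R'}+\beta'.
\end{equation}
Indeed, sample $I$ at rate $\sigma$, and let $v_i=\sum_{j\in I}(b^{\rm w}_{ij})^2$. The fourth moment of $|y'_i-\bar y_i|$ is at most $4M^4\sigma^{-3}v_i^2$. All sources of $I$ are tame, so separating far pairs from the others gives $\int v^2d\mu\le k(\eta^{14}+LD\eta^6)$. The expected mass in~\eqref{eq:second} is therefore at most $\eta k/3$, and Markov's inequality applies.

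\paragraph{The children.}
The \emph{local} children are $z_{I_l\cup J_l}$, with sign $+$, and the nonzero $z_{J_l}$, with sign $-$. They have background $0$. The \emph{outer} child is $z_{R'}$, with background $\beta'$ and sign $+$.

If $k<L$, we take $Q=Q'=\emptyset$. Then $\beta=0$, no source is large or heavy, and~\eqref{eq:tame} holds for all of $R$. Also $|B^{\rm w}z|\le LM\eta^3\le\eta$ at every target. So (Q1)--(Q4) and~\eqref{eq:second} hold, $W_0=R'=\emptyset$, and $y'=0$. In this case we omit the outer child.

\subsection{Bounding the error}

Let $P_l=Bz_{I_l\cup J_l}$ and $N_l=Bz_{J_l}$.

\begin{lemma}\label{lem:error}
Let $g:\R^2\to\R$ be bounded by $1/\eta'$, be $(1/\eta')$-Lipschitz, and vanish for $|v|\le\eta'$. Then
\[
e=g(y)-g(y')-\sum_l\big(g(P_l)-g(N_l)\big)
\]
satisfies $\int|e|\,d\mu\le k\eta'$ and $\norm e^2\le k\eta'$.
\end{lemma}

\begin{proof}
Let $E_l$ be the set of targets where $|P_l|$ or $|N_l|$ exceeds $\eta'/4$. Since $\sum_{j\in I_l\cup J_l}|z_j|\le LM$, the column bound gives $\mu(E_l)\le\eta'^{-3}$.

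If $i\in E_l$, some $j\in I_l\cup J_l$ has $|b_{ij}|\ge\eta'/(4LM)$. The row bound allows at most $16D(LM/\eta')^2$ such $j$. Each of them lies in at most $L$ of the sets $I_l\cup J_l$, because it is tame and each $J_l$ containing it uses a different neighbor. So $i$ lies in at most $\eta'^{-3}$ sets $E_l$. It follows that $|e_i|\le\eta'^{-5}$ at every target.

Call $i$ \emph{bad} if $|y_i'-\bar y_i|>\eta$, or if $i$ is linked to some $j\in I$ and one of the following holds: $i\in T^*$; $|\hat\phi_i-\phi_i|>\eta$; or $i$ is also linked to a source of $R$ far from $j$. The first case has mass at most $\eta k$ by~\eqref{eq:second}. The next two do as well, by (c) and (Q4). The last has mass at most $k\eta^{14-12}$ by~\eqref{eq:tame}. So the bad targets contribute at most $4\eta k\eta'^{-5}$ to $\int|e|\,d\mu$.

Now fix a good target $i$, and evaluate all vectors at $i$. The values $y^l=\phi+B^{\rm s}z_{R_l}$ run from $y$ to $\bar y$.
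\begin{itemize}
\item If $i$ is not linked to $I_l$, then $y^{l-1}=y^l$ and $|P_l-N_l|\le LM\eta^3\le\eta$.
\item If $i$ is linked to $I_l$, then $|\phi|\le4\eta$, and all sources of $R_{l-1}$ linked to $i$ lie in $I_l\cup J_l$. Hence $|y^{l-1}-P_l|\le5\eta$ and $|y^l-N_l|\le5\eta$.
\end{itemize}
In both cases,
\[
\big|g(y^{l-1})-g(y^l)-g(P_l)+g(N_l)\big|\le(10\eta/\eta')\,\mathbf 1_{E_l}(i).
\]
After telescoping, only $g(\bar y)-g(y')$ remains. It is at most $\eta/\eta'$ in absolute value, and it vanishes unless $|\bar y|>\eta'/2$. In that event, either $\bar y=y$, or $i\in E_l$ for the last $I_l$ linked to $i$. The load bound gives $\mu\{|y|>\eta'/2\}\le k\eta'^{-5}$, and there are at most $k$ values of $l$.

Altogether $\int|e|\,d\mu\le k\eta\eta'^{-7}$. Both claims now follow from $|e_i|\le\eta'^{-5}$ and $\eta\le\eta'^{100}$.
\end{proof}

\subsection{Budgets and descriptions}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
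Lemma~\ref{lem:error} with $g=f$ gives the required identity. To describe its error $e$, give $(h,W,\beta)$, the vector $z$, and the subsets $Q,Q'$ of its support. This takes $O(k\Lambda)$ bits, and the rest of the construction is deterministic. So $\pr(e)\lesssim k\sqrt{\Lambda\eta'}$, which is at most $k/\Lambda$.

\emph{Budgets.} A local child gets its load at level $h-1$ as its budget. The outer child gets
\[
k'=\load_{h-1}(z_{R'},\beta')+\big(k-\load_h(z,\beta)\big)+k\Lambda^{-\theta/2}.
\]
Apply Lemma~\ref{lem:error} to $g=G_{h-1}\le G_h$. It shows that the loads of the children sum to at most
\[
\load_h(z,\beta)+2\sum_l\load_{h-1}(z_{J_l},0)+k\eta'.
\]
A nonempty $J_l$ has weight at most $\Lambda^{2\theta}$, so $\sum_{j\in J_l}|z_j|\le\Lambda^{1/50}$. As $G_{h-1}(v)\le2D^2|v|^2$, its load is at most $\Lambda^{1/4}$. There are at most $k/r\le k\Lambda^{\theta-1}$ nonempty $J_l$. Hence the total load grows by at most $k\Lambda^{-\theta/2}$, and the bound on the budgets follows.

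\emph{Describing the outer background.} Recall that $k\ge L$ here. To the description of $(h,W,\beta)$, append the large entries, the centers, the exceptions in (Q2), and the sets $Q,Q'$. Include the values of $z$ on the large entries and on $Q\cup Q'$. These are $O(k/L)$ elements of $W$, so they take $O(k\Lambda/L)=O(k\Lambda^{-\theta})$ bits. The values fit within this bound, since the logarithms of the large weights sum to $O(k\log L/L)$. These data determine $W_0$ and $\beta'$. Because $\Lambda\le k\Lambda^{-\theta}$, the whole description has length at most $k'-\load_{h-1}(z_{R'},\beta')$.

\emph{The case $h\ge1$.} A ball of radius $6r$ in $\Gamma$ has size at most $\eta^{-O(r)}\le e^{\Lambda'/2}$. For a local child, take as its set the ball of radius $2r$ around $j_l$, described by the root $j_l$ and the level. For the outer child, take all sources within distance $6r$ of $W_0$. This set contains $R'$ and has size at most $k\eta^{-16}e^{\Lambda'/2}\le k'e^{\Lambda'}$. Thus (S1) and (S2) hold for all children. So does (S3), because $k'\ge L\Lambda^{-\theta/2}\ge\Lambda'^{1+\theta}$.

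\emph{The case $h=0$.} A local child has connected support in $\Gamma$. A depth-first traversal from a root describes it, with its values, in $O(\log(1/\eta))$ bits per source. For the outer child, every component of $\Gamma[R']$ meets $W_0$, and $|W_0|\le k'\eta^{-17}$. After describing $W_0$ and $\beta'$, we name one element of $W_0$ in each component and traverse from there. So any child with budget $k'$ has a description of length $O(k'\log(1/\eta))$. Its pattern has squared norm at most $k'$, which gives the stated price.
\end{proof}

\section{Building Dictionaries}\label{sec:dict}

Using all the rows as sources would make $D$ grow as the masses shrink, and would cost powers of $\log(1/\epsilon)$. We avoid this with two smaller kinds of dictionary. The first represents every vector exactly. It comes from repeated Kadison--Singer halving, as in~\cite{NOU}.

\begin{lemma}\label{lem:frames}
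Let $u_i$ be unit vectors in dimension at most $d$, with masses $\mu_i\gtrsim t$ and $\sum_i\mu_iu_iu_i^T\approx I$. In time polynomial in $d$ and $1/t$ we can find $N\approx1/t$ multisets $V_1,\dots,V_N$ of indices, each of size $O(d)$, such that $S_a=\sum_{j\in V_a}u_ju_j^T\approx I$ for all $a$. Moreover, for every vector $y$, some $a$ satisfies
\[
\sum_{j\in V_a}|y_j|^p\lesssim\int|y|^p\,d\mu .
\]
\end{lemma}

\begin{proof}
Take $\lceil\mu_i/t\rceil\approx\mu_i/t$ copies of $u_i$. Their outer products sum to a matrix $\approx I/t$. Suppose a set of copies has sum $S\succeq\lambda I$. Applying Fact~\ref{fact:ks} to the vectors $S^{-1/2}u_j$ splits it into two parts whose sums lie between $\frac12(1\pm35\lambda^{-1/2})S$.

Split all parts recursively to depth $\log_2N$. Here $N$ is the largest power of two not exceeding $c/t$ for a small constant $c$, or $N=1$ if there is none. By induction, the relative errors are dominated by a geometric series with sum at most $1/4$. So every part has $S_a\approx I$, and taking traces bounds its size. The last claim follows by averaging over $a$.
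\end{proof}

The second kind of dictionary detects residuals that are large on many rows. Its construction and our main algorithm both remove rows of similar mass in rounds, so we record the accounting once.

Suppose $m$ items have positive sizes with sum at most $\bar m$. Put $\tau=4\bar m/m$. For $l\ge0$, \emph{class} $l$ consists of the $n_l$ items with size in $(2^{-l-1}\tau,2^{-l}\tau]$. The \emph{dominant} class is one that maximizes $n_l2^{l/10}$.

\begin{lemma}\label{lem:count}
The dominant class $l$ has $n_l\gtrsim2^{-l/10}m$, and the classes $l'>l$ have total size at most $n_l2^{-l}\tau$. Fix $b>0$, and suppose rounds are run while $m>m_*$, with $\bar m$ fixed. If each round removes $\Omega(n_l)$ items and makes an error $O(2^{-l/10}\tau^b)$, then the errors sum to $O((\bar m/m_*)^b)$.
\end{lemma}

\begin{proof}
At least $3m/4$ items belong to some class, and $n_{l'}\le n_l2^{(l-l')/10}$. This gives the first two claims. The error of a round is then $O(\bar m^bm^{-1-b})$ per removed item. Finally, $\sum_{m\ge1}\max\{m,m_*\}^{-1-b}\lesssim m_*^{-b}$.
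\end{proof}

We also use the \emph{perceptron iteration} for a set $X$ of unit vectors and a step size $\delta$. Starting from a vector $\xi$, while some $v\in X$ has $|\ip v\xi|>\delta$, subtract $\delta\operatorname{sign}(\ip v\xi)v$ from $\xi$. Each step lowers $|\xi|^2$ by at least $\delta^2$. So there are at most $|\xi|^2/\delta^2$ steps, where $\xi$ is the starting vector.

\begin{lemma}\label{lem:hit}
Let $(u_i)_{i\in T}$ be unit vectors with $\sum_i\mu_iu_iu_i^T\preceq C_0I$, where $C_0=O(1)$, and let $0<\zeta\le1/2$. In polynomial time we can find $X\subseteq T$ with $|X|\lesssim(1+\mu(T))\zeta^{-8}$ such that, with high probability, for every $x$,
\[
\max_{j\in X}|\ip{u_j}x|\le1\quad\Longrightarrow\quad\mu\{i:|\ip{u_i}x|>2\}\le\zeta|x|^2 .
\]
\end{lemma}

\begin{proof}
Write $Ux=(\ip{u_i}x)_i$. Let $g(v)=\min\{1,(|v|-1)_+\}$ and $\bar m=2+2\mu(T)$. Starting from $\nu=\mu$, we shrink the support of a measure $\nu$ while maintaining
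\begin{equation}\label{eq:inv}
\Big|\int g(Ux)\,d(\nu-\mu)\Big|\le\zeta|x|^2,\qquad
\int(Uu_j)^2d\nu\le C_0+1,\qquad\nu(T)\le\bar m
\end{equation}
for all $x$ and all $j\in\operatorname{supp}\nu$. Applied to multiples of $x$, the first bound gives
\begin{equation}\label{eq:weak}
\nu\{|Ux|>\lambda\}\lesssim|x|^2/\lambda^2\qquad\text{for all }\lambda>0.
\end{equation}

While the support has size $m>m_*=C\bar m\zeta^{-8}$, let $S$ be the dominant class for the sizes $\nu_i$. Put $t=2^{-l}\tau$ and $\delta=t^{1/8}\le1/2$. The matrix $B=(\ip{u_i}{u_j})_{i,j\in S}$, with masses $\nu$, satisfies the hypotheses of Theorem~\ref{thm:local} with $D=O(1/t)$. Take $\alpha=1$ and $f(v_1,v_2)=g(\delta v_1)$.

For any $x$, the perceptron iteration on $S$ gives an integer combination $x'=\delta\sum_jz_ju_j$ with $\sum_j|z_j|\le|x|^2/\delta^2$, $|x'|\le2|x|$, and $|Ux-Ux'|\le\delta$ on $S$. By~\eqref{eq:weak} and Theorem~\ref{thm:local}, on $S$ we have
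\[
\int_S|g(Ux)-g(Ux')|\,d\nu\lesssim\delta|x|^2,\qquad
\pr(g(Ux'))\lesssim\log^C(1/t)\,|x|^2/\delta^2 .
\]
Enlarge the root set to $\operatorname{supp}\nu$. Give descriptions of constant length to the all-ones vector and to the vectors $(Uu_j)^2$. Their norms are at most $\sqrt{\bar m}$ and $O(1)$, respectively. Apply Lemma~\ref{lem:color}, noting that $\log(2+m/|S|)\lesssim\log(1/t)$, and replace $\nu_i$ by $(1+s_i)\nu_i$ on $S$.

This removes $\Omega(|S|)$ indices. The three quantities in~\eqref{eq:inv} change by $O(t^{1/8})$ times $|x|^2$, $1$ and $\bar m$. By Lemma~\ref{lem:count}, these factors sum over all rounds to $O((\bar m/m_*)^{1/8})\le\zeta$. So~\eqref{eq:inv} is maintained.

Let $X$ be the final support. If $|Ux|\le1$ on $X$, then $\int g(Ux)\,d\nu=0$. Hence $\mu\{|Ux|>2\}\le\int g(Ux)\,d\mu\le\zeta|x|^2$.
\end{proof}

\section{Removing Rows of Similar Mass}\label{sec:round}

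We now combine the two dictionaries to obtain a coloring with no logarithmic loss. In the application, the logarithm in the next statement will be absorbed by a decrease in $t$.

\begin{lemma}\label{lem:round}
Let $u_i,\mu_i,t$ be as in Lemma~\ref{lem:frames}, and let $T_0$ be a nonempty set of indices with $\mu_i\approx t$. In time polynomial in $d$ and $1/t$ we can find $s$, supported on $T_0$ and with entries in $[-1,1]$, such that the following holds with high probability. The vector $s$ has $\Omega(|T_0|)$ entries equal to $-1$, and for all $x$, with $y=(\ip{u_i}x)_i$,
\[
\Big|\int s|y|^p\,d\mu\Big|\lesssim\sqrt{t\log\Big(2+\frac d{t|T_0|}\Big)}\int|y|^p\,d\mu .
\]
\end{lemma}

\begin{proof}
Throughout, $q\ge2$ is an integer, $\delta=2^{-q}$, and $\alpha=p/2$.

\emph{The decoder.} Compute $V_1,\dots,V_N$ by Lemma~\ref{lem:frames}. Compute $X_q\subseteq T_0$ by Lemma~\ref{lem:hit}, applied to $T_0$ with $\zeta=\delta^4$. Once $\delta^{-32}\ge|T_0|$, simply take $X_q=T_0$. The $\mu$-average over $i\in T_0$ of $\sum_{j\in X_q}\ip{u_i}{u_j}^2$ is
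\[
O\big(\min\{|X_q|,\ |X_q|/\mu(T_0)\}\big)=O(\delta^{-32}).
\]
Discard every $i$ for which this sum exceeds $C\delta^{-33}$ for some $q$. By Markov's inequality, the remaining set $T$ contains at least half of $T_0$. The vector $s$ will be supported on $T$, and prices and norms refer to $T$.

For each pair $(a,q)$, form a dictionary from the vectors $S_a^{-1}u_j$ for $j\in V_a$, the vectors of $X_q$, and those of $X_{q+1}$. Let $B$ be the matrix of inner products of $(u_i)_{i\in T}$ with this dictionary. It has $O(d\delta^{-32})$ columns and meets the conditions of Theorem~\ref{thm:local} with $D=C\delta^{-33}$.

Let $\psi(v)=|v|^p\,\big(1-\big|\log_2|v|-1\big|\big)_+$, with $\psi(0)=0$. This function is bounded and Lipschitz, vanishes on $[-1,1]$, and satisfies
\begin{equation}\label{eq:dyadic}
|v|^p=\sum_{\lambda\in2^{\Z}}\lambda^p\psi(v/\lambda).
\end{equation}
Apply Theorem~\ref{thm:local} to $B$ and
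\[
f(v_1,v_2)=\omega^{-1}\big(\psi(\delta v_2/2)-\psi(\delta v_1)\big),\qquad\omega=\delta^{1+p/2}.
\]
For $q=2$, also apply it to $\psi(\delta v_1)$. Merge all these decoders into one with root set $[N]\times[d]$. The root gives $a$, and $O(q)$ further bits give $q$ and the original root. This multiplies prices by $O(\sqrt q)$. Since $Nd\lesssim d/t$, by Lemma~\ref{lem:color} it remains to show
\begin{equation}\label{eq:goal}
\pr(|y|^p)\lesssim\int|y|^p\,d\mu .
\end{equation}

\emph{Approximating $x$.} Fix $x$, and choose $a$ as in the last claim of Lemma~\ref{lem:frames}. Put $\rho(v)=\min\{v^2,|v|^{p/2}\}$ and
\[
K(\lambda)=\sum_{j\in V_a}\rho(y_j/\lambda)+\int\rho(y/\lambda)\,d\mu .
\]
Then $K(\delta\lambda)\le\delta^{-2}K(\lambda)$. Because $p/2<p<2$,
\begin{equation}\label{eq:sumK}
\sum_{\lambda\in2^\Z}\lambda^pK(\lambda)\lesssim\int|y|^p\,d\mu .
\end{equation}

Fix $\lambda$ and $q$, and let $\Delta=\delta\lambda$. In the identity $x=\sum_{j\in V_a}y_jS_a^{-1}u_j$, round each $y_j$ toward zero to a multiple of $\Delta$. Since $S_a\approx I$, the residual has squared norm $O(\Delta^2K(\Delta))$. Run the perceptron iteration on this residual with the vectors of $X_q$ and step size $\Delta$. It takes $O(K(\Delta))$ steps and leaves a residual $\xi$ that is no longer than before.

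Let $y^q=(\ip{u_i}{x-\xi})_{i\in T}$. Then $y^q=\Delta Bz^q$ for an integer vector $z^q$ that uses only $V_a$ and $X_q$, and
\begin{equation}\label{eq:load}
\sum_j|z_j^q|^\alpha+\int_T\min\{1,|Bz^q|^2\}\,d\mu\lesssim K(\Delta).
\end{equation}
The bound on the integral uses $\sum_i\mu_i\ip{u_i}\xi^2\lesssim|\xi|^2$.

By Lemma~\ref{lem:hit}, applied to $\xi/\Delta$, we have $|y_i-y_i^q|\le2\Delta$ outside a set of mass $O(\delta^4K(\Delta))$. Outside that set, $\psi(y_i/\lambda)$ and $\psi(y_i^q/\lambda)$ differ by $O(\delta)$, and both vanish unless $|y_i|>\lambda/2$. Therefore
\begin{equation}\label{eq:var}
\norm{\psi(y/\lambda)-\psi(y^q/\lambda)}^2\lesssim\delta^2K(\lambda)+\delta^4K(\delta\lambda)\lesssim\delta^2K(\lambda).
\end{equation}

\emph{Chaining.} For $z=(z^q,z^{q+1})$ we have $\omega f(Bz)=\psi(y^{q+1}/\lambda)-\psi(y^q/\lambda)$. Theorem~\ref{thm:local}, with~\eqref{eq:load} and~\eqref{eq:var}, bounds the price of this difference by
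\[
Cq^C\big(\omega K(\delta\lambda)+\omega^{-1}\delta^2K(\lambda)\big).
\]
Multiply by $\lambda^p$ and sum over $\lambda$. By~\eqref{eq:sumK}, the result is at most
\[
Cq^C\big(\omega\delta^{-p}+\omega^{-1}\delta^2\big)\int|y|^p\,d\mu=2Cq^C2^{-q(1-p/2)}\int|y|^p\,d\mu ,
\]
which is summable over $q$. The initial term $\psi(y^2/\lambda)$, where the superscript is $q=2$, has price $O(K(\lambda))$ in the same way. By~\eqref{eq:var}, the differences telescope to $\psi(y/\lambda)$. Now~\eqref{eq:dyadic} gives~\eqref{eq:goal}.
\end{proof}

\section{An Input-Sparsity Time Algorithm}\label{sec:alg}

The polynomial-time part of the algorithm is given in Figure~\ref{fig:alg}. Rows that become zero are dropped.

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.92\textwidth}
$\textsc{SelectRows}(A,p,\epsilon)$

\smallskip
Let $m_0$ be the initial number of rows. While $A$ has $m>Cd/\epsilon^2$ rows:
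\begin{enumerate}
\item Compute $2$-approximate Lewis weights $w$ of $A$.
\item If some $w_i\le\epsilon/m_0$, delete that row and restart the loop.
\item Find the dominant class $l$ for the sizes $w_i$, with $\bar m=2d$. Put $t=2^{-l}\tau$.
\item Let $A'$ consist of the rows with $w_i>t/2$. Compute $u_i,\mu_i$ for $A'$ as in~\eqref{eq:frame}.
\item Let $T_0$ be the $\lceil n_l/2\rceil$ rows of class $l$ with the smallest $\mu_i$.
\item Obtain $s$ from Lemma~\ref{lem:round}. Multiply each row $i\in T_0$ of $A$ by $(1+s_i)^{1/p}$.
\end{enumerate}
\end{minipage}}
\caption{Selecting $O(d/\epsilon^2)$ rows}
\label{fig:alg}
\end{figure}

\begin{lemma}\label{lem:alg}
\textsc{SelectRows} runs in time $\poly(m_0d/\epsilon)$. With high probability, it changes every value $\norm{Ax}_p^p$ by a factor $1\pm O(\epsilon)$.
\end{lemma}

\begin{proof}
By Fact~\ref{fact:lewis}, the deletions in Step 2 cause relative errors that sum to at most $2\epsilon$. They also ensure that $t\ge\epsilon/m_0$ in the later steps. Each pass removes a row, so the running time is polynomial. There are polynomially many calls to Lemma~\ref{lem:color}, and we make $\varphi$ small enough for a union bound.

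We check the hypotheses of Lemma~\ref{lem:round}. By monotonicity, every Lewis weight of $A'$ is at least $t/4$. The rows left out of $A'$ have total Lewis weight at most $2n_lt$, by Lemma~\ref{lem:count}. The weights sum to the rank, so the weights of the other rows increase by at most $2n_lt$ in total. At least half of class $l$ therefore has Lewis weight at most $6t$ in $A'$. Thus $\mu_i\gtrsim t$ on $A'$, and $\mu_i\approx t$ on $T_0$.

Since $d/(t|T_0|)\lesssim2^{1.1l}$, Step 6 changes $\norm{Ax}_p^p$ by at most
\[
C\sqrt{t(l+1)}\,\norm{A'x}_p^p\lesssim2^{-l/10}\sqrt\tau\,\norm{Ax}_p^p .
\]
It removes $\Omega(n_l)$ rows. By Lemma~\ref{lem:count} with $b=1/2$ and $m_*=Cd/\epsilon^2$, these relative errors sum to $O(\epsilon)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Drop zero rows, so that $n\le\nnz(A)$. For a small constant $\vartheta$, compute $n^\vartheta$-approximate Lewis weights by Fact~\ref{fact:lewis}. Sample $m_0=n^{2\vartheta}\poly(d/\epsilon)$ rows independently in proportion to them, with the usual unbiased rescaling. By part 1 of Fact~\ref{fact:lewis}, each sample contributes at most $(n^{2\vartheta}d/m_0)\norm{Ax}_p^p$. A Chernoff bound over a net of size $(C/\epsilon)^{O(d)}$, as in~\cite{Sch}, shows that with high probability the sample preserves all values $\norm{Ax}_p^p$ within $1\pm\epsilon$.

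Run \textsc{SelectRows} on the sample. The exponent in Lemma~\ref{lem:alg} does not depend on $\vartheta$. For $\vartheta$ small enough, this step therefore takes time
\[
\sqrt n\,\poly(d/\epsilon)\le n+\poly(d/\epsilon).
\]
The output consists of $O(d/\epsilon^2)$ rescaled rows of $A$. Dividing $\epsilon$ by a constant at the outset completes the proof.
\end{proof}

\end{document}
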